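\documentclass[11pt, leqno]{amsart}

\usepackage{amsfonts,amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}{Problem}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\wt}{\widetilde}
\newcommand{\nind}{\noindent}

\begin{document}

\title{On the number of moduli of surfaces of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{small}
Abstract. We determine the dimension of the moduli space of minimal surfaces of general type with $K^2=d$ for every $d\geq 105$. It is $(7d+56)/2$ for even $d$ and $(7d+45)/2$ for odd $d$, and only Horikawa surfaces attain it. For all $d$ the dimension is at most $\frac72d+52$.
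\end{small}

\vspace{5mm}

\section*{Introduction}
\nind
A curve of genus $g\geq2$ depends on $3g-3=\frac32\deg K$ moduli. For surfaces the number of moduli is not determined by the numerical invariants, and the corresponding question takes the following form.

\begin{problem}
Find the largest number of moduli of a minimal surface of general type with $K^2=d$.
\end{problem}

\nind
Here the number of moduli $M(S)$ is the dimension of the Kuranishi space of $S$. Let $\MM_d$ be Gieseker's moduli space \cite{Gi} of all surfaces of general type whose minimal model has $K^2=d$. Its local dimension at $S$ is $M(S)$, so the problem asks for $\dim\MM_d$.

Deformation theory and the Riemann--Roch theorem give
\begin{equation}\label{RR}
10\chi-2K^2\;\leq\; M(S)\;\leq\; h^1(T_S)=10\chi-2K^2+h^0(\Omega^1_S(K)),
\end{equation}
where $\chi=\chi(\OO_S)$. The left side is the count of Noether and Enriques, and $M(S)$ can exceed it by an arbitrarily large amount. The search for upper bounds goes back to Castelnuovo's work on irregular surfaces \cite{Cs}. The results closest to ours are the following.

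(i) F. Catanese \cite{Ca} proved that $M(S)\leq 10\chi+3K^2+108$ for all $S$. With Noether's inequality this gives $\dim\MM_d\leq 8d+138$. He obtained $M(S)\leq10\chi+q+1$ when $|K|$ contains a smooth curve.

(ii) I. Reider gave bounds for certain irregular surfaces \cite{Re1}, and for surfaces close to the Bogomolov--Miyaoka--Yau line \cite{Re2}.

(iii) E. Horikawa \cite{H1,H2} classified the surfaces with $K^2=2p_g-4$ and $K^2=2p_g-3$, now called \emph{Horikawa surfaces}, and studied their deformations. They have about $\frac72K^2$ moduli. The moduli of more general genus $2$ fibrations were studied by W. Seiler \cite{Se}.

We show that $\frac72$ is the correct coefficient, and we find the exact constant term for large $d$. We know of no earlier bound, valid for all surfaces of general type, that is asymptotically sharp.

Like Catanese, we estimate the last term of \eqref{RR}. A space of sections of $\Omega^1_S(K)$ either lies in a line subbundle, where it is controlled by semistability and Bogomolov's lemma, or produces many tricanonical forms by exterior multiplication. We apply this alternative to subspaces selected by the canonical map. This disposes of every surface without a genus $2$ fibration. For genus $2$ fibrations we bound the obstructions of the relative canonical model, using the description of that model in \cite{CP}.

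We work over $\mathbb C$. Throughout, $S$ is a smooth minimal projective surface of general type, and $K$, $p_g$, $q$, $\chi$ are its usual invariants. A \emph{genus $g$ fibration} on $S$ is a morphism onto a smooth curve whose general fiber is a connected curve of genus $g$.

\begin{theorem}\label{main}
Let $S$ be a minimal surface of general type.
\begin{enumerate}
\item If $K^2\geq5$, then $M(S)\leq h^1(T_S)\leq 10\chi+K^2+2$.\\

\item If $K^2\geq105$ and $S$ has no genus $2$ fibration, then
$$M(S)\leq h^1(T_S)\leq \tfrac72K^2+22.$$

\item If $K^2\geq105$ and $S$ has a genus $2$ fibration, then $M(S)\leq\frac72K^2+22$, except possibly in two cases:
\begin{itemize}
\item $K^2=2p_g-4$ and $M(S)\leq (7K^2+56)/2$;
\item $K^2=2p_g-3$ and $M(S)\leq (7K^2+45)/2$.\\
\end{itemize}

\item For every $d\geq105$,
$$\dim\MM_d=\begin{cases}(7d+56)/2&\text{if $d$ is even},\\ (7d+45)/2&\text{if $d$ is odd}.\end{cases}$$
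Every component of this dimension consists of Horikawa surfaces.\\

\item Without any restriction on $K^2$, we have $M(S)\leq\frac72K^2+52$.
\end{enumerate}
\end{theorem}

{\it Remark.} We do not determine $\dim\MM_d$ for $d\leq104$, and we have not tried to optimize the numbers $105$ and $52$. Some restriction on $d$ is needed in (4): double planes branched along curves of degree $10$ have $K^2=8$ and $57$ moduli. Our method does not give the best bound in terms of $\chi$ alone.

\section{Preliminaries}

We put
$$d=K^2,\qquad E=\Omega^1_S(K),\qquad W=H^0(S,E),\qquad w=\dim W.$$
Thus $\det E=\OO_S(3K)$. We use without further comment the Hodge index theorem, the formula $h^0(3K)=\chi+3d$, and the inequalities $1\leq\chi\leq p_g+1$, $\chi\leq\frac12d+3$ and $d\leq9\chi$; see \cite[Chapters IV and VII]{BHPV}. The other general results that we need are collected in the next statement.

\begin{theorem}\label{known}\mbox{}
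\begin{enumerate}
\item {\rm (Enoki \cite{En})} Every invertible subsheaf $L\subset\Omega^1_S$ satisfies $K\cdot L\leq\frac12K^2$.
\item {\rm (Bogomolov; see \cite[VII.4]{BHPV})} An invertible subsheaf of $\Omega^1_S$ is not big.
\item {\rm (Bombieri, Reider; see \cite[Chapter VII]{BHPV})} If $K^2\geq5$, then $|2K|$ has no base points.
\item {\rm (Xiao \cite{X})} A genus $g$ fibration of $S$ over a curve of genus $b$ satisfies
$$K^2-8(g-1)(b-1)\geq (4-4/g)\big(\chi-(g-1)(b-1)\big).$$
\item {\rm (Hartshorne \cite{Ha})} Let $C_0$ be a smooth irreducible curve of genus $\gamma$ on a smooth projective surface. If $C_0^2>4\gamma+5$, then the surface has a pencil of rational curves $F_0$ with $C_0\cdot F_0=1$.
\end{enumerate}
\end{theorem}

By Clifford's theorem and Riemann--Roch, a line bundle $A$ of non-negative degree on a smooth curve of genus $g$ satisfies
\begin{equation}\label{cliff}
h^0(A)\leq\max\{\tfrac12\deg A+1,\ \deg A-g+1\},
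\end{equation}
and the first bound applies whenever $h^1(A)\neq0$.

The \emph{rank} of a space of sections of a vector bundle is the rank of the subsheaf that it generates. A subspace of $W$ of rank one lies in $H^0(L)$ for a saturated invertible subsheaf $L\subset E$. By Theorem \ref{known} (1),
\begin{equation}\label{ss}
K\cdot L\leq\tfrac32d .
\end{equation}
For subspaces of rank two we use a standard consequence of Hopf's lemma.

\begin{lemma}\label{hopf}
Let $U$ be a space of sections of a rank two vector bundle on an integral projective variety. If $U$ has rank two, then the products $u\wedge u'$, with $u,u'\in U$, span a space of dimension at least $\dim U-1$.
\end{lemma}

\begin{proof}
Fix $u_0\neq0$ in $U$ and let $U_0=\{u\in U: u\wedge u_0=0\}$. Both $U_0$ and $U/U_0$ are non-zero, and the exterior product is a bilinear map on $U_0\times U/U_0$ without zero divisors. By Hopf's lemma \cite[Chapter III]{ACGH}, its image spans a space of dimension at least $\dim U_0+\dim U/U_0-1$.
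\end{proof}

By a \emph{pencil} we mean a rational map onto a curve, of any genus, with irreducible general member. We write $F\subset S$ for that member.

\begin{lemma}\label{pencil}
If $d\geq10$ and $S$ has no genus $2$ fibration, then $K\cdot F\geq4$ for every pencil on $S$.
\end{lemma}

\begin{proof}
We have $K\cdot F>0$ and $F^2\geq0$. If $K\cdot F\leq3$, then $dF^2\leq9$, so $F^2=0$. The pencil then has no base points, and $K\cdot F=2$ by parity. Hence it is a genus $2$ fibration.
\end{proof}

Let $|N|$ be a complete linear system on $S$ without fixed components. Choose a composite of blow-ups $\sigma:\wt S\to S$ such that the moving part $|H|$ of $|\sigma^*N|$ has no base points, and put
$$l=h^0(N),\qquad x=K\cdot N=\sigma^*K\cdot H,\qquad h=H^2\leq N^2 .$$
Let $\varphi:\wt S\to\PP^{l-1}$ be the associated morphism. When $\varphi$ is generically finite, a general $C\in|H|$ is smooth and irreducible. Since $K_{\wt S}-\sigma^*K$ is effective, its genus satisfies
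\begin{equation}\label{genus}
2g(C)-2\geq h+x .
\end{equation}
The next lemma is the familiar analysis of the canonical map (compare \cite{Be}), carried out for an arbitrary system.

\begin{lemma}\label{systems}
Assume that $l\geq2$.
\begin{enumerate}
\item If the image of $\varphi$ is a curve, then $(l-1)K\cdot F\leq x$ for some pencil.
\item If $\varphi$ is generically finite of degree different from $2$, then
$$3l-6\leq\max\{h+1,\ \tfrac12(3h-x)\}.$$
\item If $\varphi$ has degree $2$, then either $8l\leq3h+26$, or $(l-2)K\cdot F\leq2x$ for some pencil. If moreover $h<4l-8$, then a resolution of the image of $\varphi$ has geometric genus $0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In this case $N$ is numerically equivalent to $aF$ with $a\geq l-1$.

(2) The image has degree at least $l-2$, so $h\geq3l-6$ if $\deg\varphi\geq3$. Suppose that $\varphi$ is birational. It maps $C$ birationally onto a non-degenerate curve of degree $h$ in $\PP^{r}$, where $r=l-2$. From \eqref{cliff} and \eqref{genus} we get $h\geq2r$. A general hyperplane section of this curve therefore imposes at least $2r-1$ conditions on quadrics \cite[Chapter III, \S 2]{ACGH}. Hence
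$$h^0(2H|_C)\geq(r+1)+(2r-1)=3l-6 .$$
Now apply \eqref{cliff} and \eqref{genus} to $2H|_C$.

(3) Let $\Sigma$ be a resolution of the image, and let $C_0\subset\Sigma$ be the pull-back of a general hyperplane. It is a smooth irreducible curve, of genus $\gamma$ say. Put $\delta=C_0^2=h/2$. The bundle $\OO_{C_0}(C_0)$ has at least $l-1$ sections. If it is special, then $\delta\geq2l-4$. Thus $h\geq4l-8$ and $8l\leq3h+26$, and we are done.

If it is not special, then $\gamma\leq\delta-l+2$, and so
$$K_\Sigma\cdot C_0=2\gamma-2-\delta\leq\delta-2l+2 .$$
For $h<4l-8$ this is negative. As $C_0$ is nef, it follows that $p_g(\Sigma)=0$.

It remains to prove the alternative. If $\delta\leq4\gamma+5$, then $4l\leq3\delta+13$, that is, $8l\leq3h+26$. Otherwise Theorem \ref{known} (5) gives a pencil on $\Sigma$ whose members map onto lines. It induces a pencil on $S$ whose general member $F$ imposes at most two conditions on $|N|$. Some divisor of $|N|$ then contains $\lfloor(l-1)/2\rfloor$ general members. Since $K$ is nef, $(l-2)K\cdot F\leq2x$.
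\end{proof}

\begin{lemma}\label{line}
Assume that $d\geq10$ and that $S$ has no genus $2$ fibration.
\begin{enumerate}
\item If $0\leq t\leq\frac43d$ and $D$ is a divisor with $K\cdot D\leq t$, then $h^0(D)\leq\frac12t+3$.
\item A subspace of $W$ of rank at most one has dimension at most $\frac34d+3$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first show, in the notation above, that
\begin{equation}\label{half}
N^2\leq\tfrac43x\quad\text{implies}\quad l\leq\tfrac12x+3 .
\end{equation}
We may assume that $l\geq2$, and we combine Lemmas \ref{pencil} and \ref{systems}. In the first case of Lemma \ref{systems} we get $l\leq\frac14x+1$. In the second case $3l-6\leq\frac32x+1$. In the third case either $8l\leq4x+26$, which forces $2l\leq x+6$ because $l$ and $x$ are integers, or $4(l-2)\leq2x$. This proves \eqref{half}.

(1) We may assume that $|D|$ is not empty. Its moving part $N$ has $x\leq t$, and $N^2\leq x^2/d\leq\frac43x$. So \eqref{half} applies.

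(2) Let the subspace be non-zero and contained in $H^0(L)$, with $L\subset E$ invertible. Let $N$ be the moving part of $|L|$. Then $x\leq\frac32d$ by \eqref{ss}, and $\OO_S(N-K)$ is a subsheaf of $\Omega^1_S$. If $x\leq d$, we use (1). If $x>d$, then $K\cdot(N-K)>0$. As $N-K$ is not big, we must have $(N-K)^2\leq0$. Hence $N^2\leq2x-d\leq\frac43x$, and \eqref{half} gives $l\leq\frac34d+3$.
\end{proof}

\section{Proof of Assertion (1) of Theorem \ref{main}}

By \eqref{RR}, the assertion is contained in the following lemma.

\begin{lemma}\label{general}
We always have $w\leq\chi+3d+1$. If $d\geq5$, then $w\leq3d+2$.
\end{lemma}

\begin{proof}
Suppose that $W$ has rank one, so that $W=H^0(L)$ with $L\subset E$ invertible. Let $N$ be the moving part of $|L|$, and assume that $w\geq2$. If $|N|$ is composed with a pencil, then $w\leq K\cdot N+1\leq\frac32d+1$. Otherwise $w\leq N^2+2\leq\frac94d+2$. In either case both bounds hold.

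Suppose that $W$ has rank two. Lemma \ref{hopf} gives $w\leq h^0(3K)+1$, which is the first bound. If $d\geq5$, a general $C\in|2K|$ is smooth and irreducible, and $W$ still has rank two on $C$. By Theorem \ref{known} (1) we have $H^0(E(-C))=H^0(\Omega^1_S(-K))=0$, so $W$ restricts injectively to $C$. The exterior products of the restricted sections lie in the image of $H^0(S,3K)$ in $H^0(C,3K|_C)$. This image has dimension $\chi+3d-p_g\leq3d+1$. Lemma \ref{hopf}, applied on $C$, gives $w\leq3d+2$.
\end{proof}

\section{Proof of Assertion (2) of Theorem \ref{main}}

We prove a more precise statement, which will also be used for Assertion (5).

\begin{lemma}\label{nogenus2}
If $d\geq10$ and $S$ has no genus $2$ fibration, then
$$h^1(T_S)\leq\max\Big\{\frac{7d+44}{2},\ \frac{13d+194}{4},\ \frac{10d+118}{3}\Big\}.$$
\end{lemma}

For $d\geq105$ all three numbers are smaller than $(7d+45)/2$. Since $2h^1(T_S)$ is an integer, Assertion (2) follows.

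When the canonical map is generically finite, we apply the notation of Lemma \ref{systems} to the moving part $N$ of $|K|$. Then $l=p_g\geq3$. As $\sigma^*K-H$ is effective, and $H$ and $\sigma^*K$ are nef, we have
\begin{equation}\label{hxd}
h\leq x\leq d .
\end{equation}
The three numbers in Lemma \ref{nogenus2} come from the following three cases.

\subsection{The case where the canonical map is not generically finite}
We have $d\geq4(p_g-1)$. This is trivial for $p_g\leq1$, and otherwise it follows from Lemmas \ref{pencil} and \ref{systems} (1). Thus $4\chi\leq d+8$, and Assertion (1) gives $h^1(T_S)\leq(7d+44)/2$.

\subsection{The case $h<3p_g-7$}
By \eqref{hxd} and Lemma \ref{systems} (2), the canonical map has degree $2$. It defines an involution $\iota$, which is biregular because $S$ is minimal. Let $\Sigma$ be a resolution of $S/\iota$. Since $h<4p_g-8$, Lemma \ref{systems} (3) shows that $\chi(\OO_\Sigma)\leq1$.\\

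{\bf Claim:} $8\chi\leq3d+34$.\\

We prove the claim at the end of this subsection. The fixed locus of $\iota$ consists of a smooth curve $R$ and $k$ isolated points. By the holomorphic Lefschetz formula \cite{AS}, the alternating sum of the traces of $\iota$ on the cohomology of $\OO_S(mK)$ is
$$\tfrac14\big(k+(-1)^m(2m-1)K\cdot R\big).$$
For $m=0$ this sum equals $2\chi(\OO_\Sigma)-\chi$, so $K\cdot R=k+4\chi-8\chi(\OO_\Sigma)$. For $m=3$ the higher cohomology vanishes. Hence the invariant part of $H^0(3K)$ has dimension
$$\tfrac12\big(\chi+3d+\tfrac14(k-5K\cdot R)\big)=\tfrac12(3d-4\chi-k)+5\chi(\OO_\Sigma)\leq\tfrac32d-2\chi+5 .$$

Decompose $W$ into the two eigenspaces of $\iota$. The exterior product of two elements of the same eigenspace is invariant. By Lemma \ref{hopf}, an eigenspace of rank two has dimension at most $\frac32d-2\chi+6$. By Lemma \ref{line} (2), an eigenspace of smaller rank has dimension at most $\frac34d+3$. Therefore
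$$w\leq\max\{3d-4\chi+12,\ \tfrac32d+6\}.$$
With \eqref{RR} and the claim, this gives
$$h^1(T_S)\leq\max\{6\chi+d+12,\ 10\chi-\tfrac12d+6\}\leq\frac{13d+194}{4}.$$

It remains to prove the claim. It holds whenever $8p_g\leq3d+26$. By Lemma \ref{systems} (3) we may therefore assume that there is a pencil with $(p_g-2)K\cdot F\leq2d$. We know that $K\cdot F\geq4$.

If $K\cdot F\geq6$, then $3d\geq9p_g-18\geq8p_g-26$.

If $K\cdot F=5$, then $F^2$ is odd, so $d\leq25$ and $p_g\leq12$. In this range $3d\geq\frac{15}2p_g-15\geq8p_g-26$.

If $K\cdot F=4$, then $F^2$ is even and $dF^2\leq16$, so $F^2=0$. The pencil is a genus $3$ fibration, and Theorem \ref{known} (4) gives $3d\geq8\chi+32(b-1)\geq8\chi-32$.

\subsection{The case $h\geq3p_g-7$}
Here $3\chi\leq h+10$. If $h<\frac{25}{36}d$, then Assertion (1) already gives
$$h^1(T_S)\leq\tfrac{10}3(h+10)+d+2<\frac{10d+118}{3}.$$
So we assume that $h\geq\frac{25}{36}d$. Since $x^2\geq hd$, we have $x\geq\frac56d$. We will show that
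\begin{equation}\label{goal}
w\leq3d-h+6 .
\end{equation}
This suffices, because it yields
$$h^1(T_S)\leq10\chi+d-h+6\leq\frac{7h+3d+118}{3}\leq\frac{10d+118}{3}.$$

If $W$ has rank at most one, \eqref{goal} follows from Lemma \ref{line} (2). Assume that it has rank two, and regard it as a space of sections of $\sigma^*E$. Let $C\in|H|$ be general, of genus $g$. The bundle $E_C=\sigma^*E|_C$ has degree $3x$, and $W$ has rank two on $C$. The curve $\sigma(C)$ belongs to $|N|$, and $N^2\leq K\cdot N$. Adjunction on $S$ and \eqref{genus} thus give
\begin{equation}\label{genus2}
h+x\leq2g-2\leq2x .
\end{equation}

Put $a=\frac32d-x+3$. The divisor $3K-2N$ has degree $3d-2x\leq\frac43d$ with respect to $K$. By Lemma \ref{line} (1),
\begin{equation}\label{twice}
h^0(3\sigma^*K-2H)\leq h^0(3K-2N)\leq a .
\end{equation}
The restriction of $3\sigma^*K-H$ to $C$ has degree $3x-h$. From \eqref{cliff}, \eqref{hxd}, \eqref{genus2} and \eqref{twice} we obtain
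\begin{equation}\label{once}
h^0(3\sigma^*K-H)\leq a+\tfrac12(5x-3h)+1 .
\end{equation}

Let $W_1\subset W$ be the space of sections vanishing on $C$. If it has rank two, its exterior products vanish twice along $C$, so $\dim W_1\leq a+1$ by Lemma \ref{hopf} and \eqref{twice}. If it has rank one, it lies in $H^0(L-N)$ for a saturated $L\subset E$. Here $K\cdot(L-N)\leq\frac32d-x$, so $\dim W_1\leq a$ by Lemma \ref{line} (1). In all cases
\begin{equation}\label{restr}
w\leq a+1+\dim W|_C .
\end{equation}

If $H^1(E_C)=0$, then $\dim W|_C\leq3x-2(g-1)\leq2x-h$. Hence $w\leq\frac32d+x-h+4$, which implies \eqref{goal}.

If $H^1(E_C)\neq0$, there is a non-zero map $E_C\to\omega_C$. It gives an exact sequence
$$0\longrightarrow A\longrightarrow E_C\longrightarrow Q\longrightarrow0,$$
where $Q\subset\omega_C$ is a special line bundle. By \eqref{genus2}, $\deg A\geq x>0$. Let $W'$ be the kernel of $W\to H^0(Q)$, and put $r=w-\dim W'$. As $W$ has rank two on $C$, we have $r\geq1$. Clifford's theorem gives $\deg Q\geq2r-2$. Moreover $\dim W|_C\leq h^0(A)+r$. According to \eqref{cliff} there are two possibilities.\\

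{\bf Case 1: $h^0(A)\leq\frac12\deg A+1$.}\\
Then $\dim W|_C\leq\frac32x+2$. By \eqref{restr}, $w\leq\frac32d+\frac12x+6$, which implies \eqref{goal}.\\

{\bf Case 2: $h^0(A)\leq\deg A-g+1$.}\\
Then $h^0(A)\leq3x-(2r-2)-\frac12(h+x)$, and \eqref{restr} gives
\begin{equation}\label{plus}
w+r\leq a+\tfrac12(5x-h)+3 .
\end{equation}
Along $C$ all elements of $W'$ lie in $A$, so their exterior products vanish on $C$. If $W'$ has rank two, Lemma \ref{hopf} and \eqref{once} give
\begin{equation}\label{minus}
w-r\leq a+\tfrac12(5x-3h)+2 .
\end{equation}
The right side equals $\frac32(d+x-h)+5$. By Lemma \ref{line} (2), the inequality therefore also holds when $W'$ has rank at most one. Adding \eqref{plus} and \eqref{minus}, we find
$$2w\leq3d+3x-2h+11\leq6d-2h+11 .$$
This proves \eqref{goal}, and with it Lemma \ref{nogenus2}.

\section{Proof of Assertion (3) of Theorem \ref{main}}

Assume that $S$ has a genus $2$ fibration over a curve $B$ of genus $b$. Let $f:Y\to B$ be its relative canonical model, obtained by contracting the $(-2)$-curves in the fibers. Put
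$$\omega=\omega_{Y/B},\qquad V_n=f_*\omega^n,\qquad V=V_1,\qquad\lambda=\deg V .$$
The rank two bundle $V$ is nef \cite{Fu}, and $\lambda=\chi+1-b$. For $n\geq2$ we have $R^1f_*\omega^n=0$ and $\deg V_n=\lambda+\binom n2\big(d-8(b-1)\big)$.

We use the structure of the relative canonical algebra, which goes back to Horikawa \cite{H3}, in the form given in \cite[Section 4]{CP}. Near a point $P\in B$ with local parameter $t$,
\begin{equation}\label{algebra}
\bigoplus_{n\geq0}V_n=\OO_B[x_0,x_1,y,z]\big/\big(t^{s_P}y-c_2(x_0,x_1),\ z^2-c_6(x_0,x_1,y)\big).
\end{equation}
The variables have weights $1,1,2,3$, the polynomial $c_i$ has weight $i$ and coefficients in $\OO_B$, and the integers $s_P\geq0$ are almost all zero. The element $z$ generates a line bundle $\mathcal Z$, the rank one eigensheaf of the hyperelliptic involution in $V_3$.

Put $\Delta=\sum s_PP$ and $\tau=\deg\Delta$. By \eqref{algebra}, the injections $\Sym^2V\to V_2$ and $\Sym^3V\oplus\mathcal Z\to V_3$ have cokernels of lengths $\tau$ and $2\tau$. Comparing degrees gives
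\begin{equation}\label{inv}
d=2\lambda+\tau+8(b-1),\qquad\deg\mathcal Z=\lambda+\tau .
\end{equation}
Finally, put $\eta=h^1(V\otimes\omega_B^2)$.

\begin{lemma}\label{fibration}
We have $M(S)\leq7\lambda-2\tau+\eta+\epsilon$, where $\epsilon\geq0$ satisfies
$$\epsilon\leq3\lambda+\tau+3b\qquad\text{and}\qquad\epsilon\leq\max\{0,\ 7\tau-2\lambda+6b-3\}.$$
Moreover, every quotient line bundle of $V$ has degree at least $\frac14(\lambda-\tau)$.
\end{lemma}

We first deduce Assertion (3). If $\epsilon>0$, twice the first bound plus three times the second gives $5\epsilon\leq23\tau+24b$. This also holds if $\epsilon=0$. By \eqref{inv} we have $\frac72d+28=7\lambda+\frac72\tau+28b$, and hence
\begin{equation}\label{g2bound}
M(S)\leq\tfrac72d+28-\tfrac9{10}\tau-23b+\eta .
\end{equation}
Now $\eta=h^0(V^*\otimes\omega_B^{-1})$ and $V$ is nef. So $\eta\leq2$ if $b\geq1$. If $b=0$, write $V=\OO(a_1)\oplus\OO(a_2)$ with $0\leq a_1\leq a_2$. Then
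\begin{equation}\label{eta}
\eta=\max\{0,3-a_1\}+\max\{0,3-a_2\}\leq6 .
\end{equation}

Let $d\geq105$. If $b\geq1$, then \eqref{g2bound} gives $M(S)\leq\frac72d+7$. Let $b=0$. Since $\lambda>\chi\geq d/9$, we have $a_2\geq3$ and $\eta\leq3$. For $\tau\geq10$ it follows from \eqref{g2bound} that $M(S)\leq\frac72d+22$.

For $\tau\leq9$ we have $\lambda\geq52$. Lemma \ref{fibration} then gives $\epsilon=0$ and $a_1\geq3$, so that $\eta=0$. Consequently
$$M(S)\leq7\lambda-2\tau=\tfrac12(7d+56-11\tau).$$
Also $p_g=h^0(V\otimes\omega_B)=\lambda-2$, so $d=2p_g-4+\tau$. The values $\tau=0$ and $\tau=1$ are the two exceptions in Assertion (3), and $\tau\geq2$ gives $M(S)\leq\frac72d+17$.

\subsection{Proof of Lemma \ref{fibration}}

We estimate the obstruction space of $Y$ instead of that of $S$.\\

{\bf Step 1.}\\

The surface $Y$ has only rational double points, and $S$ is its minimal resolution. By Burns and Wahl \cite{BW}, the Kuranishi space of $S$ is finite over that of $Y$, and
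$$\sum_i(-1)^i\dim\Ext^i(\Omega^1_Y,\OO_Y)=\chi(T_S).$$
The term with $i=0$ is $h^0(T_S)=0$. Using \eqref{inv}, we get
\begin{equation}\label{step1}
M(S)\leq\dim\Ext^1(\Omega^1_Y,\OO_Y)=6\lambda-2\tau-6(b-1)+\dim\Ext^2(\Omega^1_Y,\OO_Y).
\end{equation}

{\bf Step 2.}\\

The relative Ext sheaf $\sExt^2_f(\Omega^1_{Y/B},\OO_Y)$ is zero.

Over a small open set $U\subset B$, the presentation \eqref{algebra} embeds $f^{-1}(U)$ in $\mathbf P=\PP(1,1,2,3)\times U$ as a complete intersection of type $(2,6)$. All forms of weight prime to $6$ vanish at the singular points of $\mathbf P$. Since $\omega$ is invertible and relatively ample, $Y$ avoids these points. So $\OO_{\mathbf P}(1)$ restricts to $\omega$, and there is a locally free resolution
\begin{equation}\label{conormal}
0\longrightarrow\omega^{-2}\oplus\omega^{-6}\longrightarrow\Omega^1_{\mathbf P/U}|_Y\longrightarrow\Omega^1_{Y/B}\longrightarrow0 .
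\end{equation}
The assertion follows from $R^1f_*(\omega^2\oplus\omega^6)=0$ and $R^2f_*=0$.\\

{\bf Step 3.}\\

Let $\TT=\sExt^1_f(\Omega^1_{Y/B},\OO_Y)$. It is a coherent sheaf of rank three on $B$, and its fiber at a general point $P$ is the space of first order deformations of $f^{-1}(P)$. We define
$$\epsilon=h^1(B,\TT).$$
By Step 2 and the Leray spectral sequence, $\dim\Ext^2(\Omega^1_{Y/B},\OO_Y)=\epsilon$. The exact sequence $0\to f^*\omega_B\to\Omega^1_Y\to\Omega^1_{Y/B}\to0$ shows that
$$\dim\Ext^2(\Omega^1_Y,\OO_Y)\leq\epsilon+h^2(f^*\omega_B^{-1}).$$
By duality and Riemann--Roch,
$$h^2(f^*\omega_B^{-1})=h^0(V\otimes\omega_B^2)=\lambda+6(b-1)+\eta .$$
Substituting in \eqref{step1}, we obtain $M(S)\leq7\lambda-2\tau+\eta+\epsilon$.\\

{\bf Step 4.}\\

We prove the first bound on $\epsilon$. The natural map $\Omega^1_{Y/B}\to\omega$ induces a map
$$V_2^*=R^1f_*\omega^{-1}\longrightarrow\TT,$$
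which is an isomorphism at the generic point. Hence $\epsilon\leq h^1(V_2^*)$. The bundle $V_2$ is nef, as it contains the nef bundle $\Sym^2V$ of the same rank. So $h^0(V_2^*)\leq3$. Since $\deg V_2=3\lambda+\tau$, Riemann--Roch gives $\epsilon\leq3\lambda+\tau+3b$.\\

{\bf Step 5.}\\

Consider the bundle $\mathcal A=\Sym^6V\otimes\mathcal Z^{-2}$, of slope $\lambda-2\tau$. Eliminating $y$ from \eqref{algebra} puts the generic fiber in the form $z^2=\Phi(x_0,x_1)$, where $\Phi$ is a sextic without multiple factors. As $c_6$ has degree at most $3$ in $y$, the sextic $\Phi$ is a global section of $\mathcal A(3\Delta)$.

A local section $c'$ of $\mathcal A$ defines a first order deformation of $Y$ over an open subset of $B$, in which $c_6$ is varied in the direction $c'$. In terms of \eqref{conormal}, this is the composite $\mathcal A\to f_*\omega^6\to\TT$. At the generic point it is the Kodaira--Spencer map for the variation of $\Phi$, which does not depend on the presentation. We thus obtain a global homomorphism
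$$\mathcal A\longrightarrow\TT/\text{torsion}.$$
Let $\mathcal Q$ be its image. Every deformation of a smooth curve of genus $2$ comes from a variation of its sextic, so $\mathcal Q$ has rank three. Therefore
\begin{equation}\label{epsQ}
\epsilon\leq h^1(\mathcal Q)=h^0(\mathcal Q^*\otimes\omega_B).
\end{equation}
Linear changes of $x_0,x_1$ give trivial deformations. So at the generic point the sextics $x_i\,\partial\Phi/\partial x_j$, and with them $\Phi$, map to zero in $\mathcal Q$.\\

{\bf Step 6.}\\

Every quotient line bundle $\mathcal L$ of $\mathcal Q$ satisfies
\begin{equation}\label{quot}
\deg\mathcal L\geq\lambda-2\tau-\tfrac13(\lambda+\tau)=\tfrac13(2\lambda-7\tau).
\end{equation}
We prove this together with the last statement of the lemma.

If $V$ is semistable, so is $\mathcal A$. Then $\deg\mathcal L\geq\lambda-2\tau$, and the quotient line bundles of $V$ have degree at least $\frac12\lambda$. Both statements follow.

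Otherwise let $V'\subset V$ be the destabilizing line subbundle, of degree $\frac12(\lambda+\nu)$ with $\nu>0$. Choose a basis $x_0,x_1$ of $V$ at the generic point with $x_0\in V'$. Let $\mathcal A^j\subset\mathcal A$ be the subbundle of sextics divisible by $x_0^j$. The line bundle $\mathcal A^j/\mathcal A^{j+1}$ has degree $\lambda-2\tau+(j-3)\nu$. If $j$ is the largest index for which $\mathcal A^j\to\mathcal L$ is non-zero, then
\begin{equation}\label{graded}
\deg\mathcal L\geq\lambda-2\tau+(j-3)\nu .
\end{equation}
Write $\Phi=\sum_i\phi_ix_0^ix_1^{6-i}$. Since $x_0^2$ does not divide $\Phi$, one of $\phi_0,\phi_1$ is non-zero.

Suppose that $\phi_0\neq0$. Then $\Phi$ gives a non-zero section of $(\mathcal A/\mathcal A^1)(3\Delta)$, so $3\nu\leq\lambda+\tau$. The sextics $\Phi$ and $x_0\,\partial\Phi/\partial x_1$ begin with $\phi_0x_1^6$ and $6\phi_0x_0x_1^5$. They span $\mathcal A/\mathcal A^2$ generically and map to zero in $\mathcal L$. Hence $j\geq2$, and \eqref{graded} gives \eqref{quot}.

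Suppose that $\phi_0=0$. Then $\Phi$ gives a non-zero section of $(\mathcal A^1/\mathcal A^2)(3\Delta)$, so $2\nu\leq\lambda+\tau$. The sextics $x_1\,\partial\Phi/\partial x_0$, $\Phi$ and $x_0\,\partial\Phi/\partial x_1$ begin with $\phi_1x_1^6$, $\phi_1x_0x_1^5$ and $5\phi_1x_0^2x_1^4$. They span $\mathcal A/\mathcal A^3$ generically. Hence $j\geq3$, and \eqref{quot} follows again.

In both cases $2\nu\leq\lambda+\tau$. So every quotient line bundle of $V$ has degree at least $\frac12(\lambda-\nu)\geq\frac14(\lambda-\tau)$.\\

{\bf Step 7.}\\

By \eqref{quot}, the line subbundles of $\mathcal Q^*\otimes\omega_B$ have degree at most
$$\mu=2b-2-\tfrac13(2\lambda-7\tau).$$
If $\mu<0$, this bundle has no non-zero sections. If $\mu\geq0$, no non-zero section vanishes at $\lfloor\mu\rfloor+1$ distinct points, so $h^0(\mathcal Q^*\otimes\omega_B)\leq3(\mu+1)$. With \eqref{epsQ} we conclude that $\epsilon\leq\max\{0,7\tau-2\lambda+6b-3\}$. This finishes the proof of Lemma \ref{fibration}.

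\section{Proof of Assertions (4) and (5) of Theorem \ref{main}}

For Assertion (4) we need surfaces attaining the two exceptional bounds in (3). They were constructed by Horikawa \cite{H1,H2}. We recall the construction and count the parameters.

\begin{lemma}\label{exist}
For every $p\geq54$ there are families of minimal surfaces with $p_g=p$ such that
\begin{enumerate}
\item $K^2=2p-4$, and the image in $\MM_{2p-4}$ has dimension at least $7p+14$;
\item $K^2=2p-3$, and the image in $\MM_{2p-3}$ has dimension at least $7p+12$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ be the Hirzebruch surface $\mathbb F_0$ if $p$ is even, and $\mathbb F_1$ if $p$ is odd. It is a del Pezzo surface with a six-dimensional automorphism group. Let $\Gamma$ be a fiber of a ruling, and let $A$ be the very ample class with $A\cdot\Gamma=1$ and $A^2=p-2$. Then $K_\Sigma\cdot A=-p$ and $h^0(A)=p$. By Riemann--Roch and Kodaira vanishing,
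$$\dim|2A-2K_\Sigma|=7p+20,\qquad\dim|2A+\Gamma-2K_\Sigma|=7p+27 .$$

(1) Let $\pi:S\to\Sigma$ be the double cover branched along a smooth $D\in|2A-2K_\Sigma|$. Then $K=\pi^*A$ is ample, $K^2=2p-4$ and $p_g=p$. The canonical map is $\pi$ followed by the embedding defined by $A$. So $S$ determines $D$ up to automorphisms of $\Sigma$, and these surfaces depend on at least $7p+20-6$ moduli.

(2) Choose a fiber $\Gamma$ and distinct points $u,v\in\Gamma$. This choice depends on three parameters. The curves $D'\in|2A+\Gamma-2K_\Sigma|$ with multiplicity at least $3$ at $u$ and $v$ form a system of dimension at least $7p+15$. It contains $3\Gamma+|2A-2\Gamma-2K_\Sigma|$, so its general member is smooth outside $\Gamma$.

Let $t$ be a local equation of $\Gamma$ pulled back from the base of the ruling, and let $x_0,x_1$ be fiber coordinates vanishing at $u$ and $v$. Since $H^1(2A-3\Gamma-2K_\Sigma)=0$, some member has equation $x_0^3x_1^3+t^3(x_0^6+x_1^6)$ modulo $t^4$. Therefore, for general $D'$, the only singularities of $D=\Gamma+D'$ are ordinary quadruple points at $u$ and $v$.

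Blow up $u$ and $v$, and let $\pi$ be the double cover of the resulting surface branched along the strict transform of $D$. The strict transform $\widehat\Gamma$ of $\Gamma$ is a $(-2)$-curve in the branch locus, so $\pi^*\widehat\Gamma=2G$ for a $(-1)$-curve $G$. The cover has canonical class $\pi^*(A+\widehat\Gamma)$. Let $S$ be obtained by contracting $G$. Its canonical class pulls back to $\pi^*A+G$, which is nef with self-intersection $2p-3$. The curve $\widehat\Gamma$ is a fixed component of $|A+\widehat\Gamma|$. Hence $p_g=p$, and the canonical map again recovers $\Sigma$ and $D$. These surfaces depend on at least $(7p+15)+3-6$ moduli.
\end{proof}

Let $d\geq105$, and write $d=2p-4$ or $d=2p-3$ according to its parity. Lemma \ref{exist} gives $\dim\MM_d\geq(7d+56)/2$ in the first case and $\dim\MM_d\geq(7d+45)/2$ in the second. Assertions (2) and (3) give the opposite inequalities. They also show that every surface with $M(S)>\frac72d+22$ is a Horikawa surface. This proves Assertion (4).\\

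We turn to Assertion (5). If $S$ has a genus $2$ fibration, then \eqref{g2bound} and \eqref{eta} give $M(S)\leq\frac72d+34$. If it has none and $d\geq10$, Lemma \ref{nogenus2} gives $M(S)\leq\frac72d+46$. For $d\leq9$ we use Lemma \ref{general} and $\chi\leq\lfloor d/2\rfloor+3$. When $5\leq d\leq9$, they give
$$M(S)\leq10\lfloor d/2\rfloor+d+32\leq\tfrac72d+52 .$$
When $d\leq4$, they give $M(S)\leq11\chi+d+1\leq\frac72d+46$. The proof of Theorem \ref{main} is complete.

\end{document}
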